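\documentclass[a4paper,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=80pt]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\s}[1]{\mathcal{#1}}
\newcommand{\vep}{\varepsilon}
\newcommand{\vph}{\varphi}
\newcommand{\ox}{\otimes}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Main Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{cor*}{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

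\begin{document}

\title{Hyperbolic Volume as an Invariant of Group von Neumann Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Mostow rigidity, the fundamental group of a closed hyperbolic manifold of dimension $n\geq 3$ determines its volume.
We prove that for $n\geq 4$ the group von Neumann algebra already does so, and that amplification by $\alpha$ divides the volume by $\alpha^2$.
Hence these II$_1$ factors have trivial fundamental group, and only finitely many closed hyperbolic $n$-manifolds share the same factor.
Given two such groups with the same factor, we linearise the relations of one along a deformation coming from the other.
This forces the two length functions to be close on average, and a functional equation for a joint Poincar\'e series then equates the volumes.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem on II$_1$ factors is to decide how much of a discrete group $\Gamma$ is retained by its von Neumann algebra $\s{L}\Gamma$.
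Lattices in Lie groups are the classical test case \cite{dlH95}.
Cowling and Haagerup \cite{CH89} separated the factors of lattices in $\mathrm{Sp}(n,1)$ for different $n$, but their invariant depends only on the ambient Lie group.
For two lattices in the same Lie group, the first number one would like to recover is the covolume.

We study this question for fundamental groups $\Gamma$ of closed hyperbolic $n$-manifolds, and write $\vol(\Gamma)$ for the volume of the manifold.
In dimension two it was recently answered in the negative.
Shlyakhtenko \cite{S26} showed that the factors of orientable surface groups are free group factors, and the free group factors are all isomorphic \cite{OAI26}.
We prove that from dimension four on the answer is positive.
Below, $\s{M}^\alpha$ is the amplification of a II$_1$ factor $\s{M}$ by $\alpha>0$.

\begin{thm*}[See Theorem \ref{thm:MR}]
Let $\Gamma$ and $\Lambda$ be fundamental groups of closed hyperbolic manifolds of the same dimension $n\geq 4$.
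If $\s{L}\Gamma\cong(\s{L}\Lambda)^\alpha$, then $\vol(\Lambda)=\alpha^2\vol(\Gamma)$.
\end{thm*}

\noindent
Together with Wang's finiteness theorem, this gives Mostow rigidity for the factors up to a finite ambiguity.

\begin{cor*}[See Corollary \ref{cor:MR}]
For $\Gamma$ as above, $\s{L}\Gamma$ has trivial fundamental group, and it is the factor of only finitely many closed hyperbolic $n$-manifolds.
Finite covers of different degrees have non-isomorphic factors.
\end{cor*}

Results in neighbouring settings suggest such a statement.
For even $n$ the volume is proportional to an $L^2$-Betti number, and is therefore an orbit equivalence invariant by Gaboriau's theorem \cite{Ga02}.
Bader, Furman, and Sauer \cite{BFS13} proved that hyperbolic lattices are rigid for measure equivalence under an integrability assumption.
Popa's first factors with trivial fundamental group \cite{Po06} were obtained by transferring $L^2$-Betti numbers through a Cartan subalgebra.
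That route is closed here, because $\s{L}\Gamma$ is strongly solid \cite{Si11}.
The $L^2$-Betti numbers of Connes and Shlyakhtenko \cite{CS05} and the $1$-bounded entropy \cite{HJK21} both scale by $\alpha^{-2}$ under amplification, but neither is known to compute the volume.
For $n\geq3$, Shlyakhtenko's theorem \cite{S16} shows that $\s{L}\Gamma$ is strongly $1$-bounded, which separates these factors from the free group factors but not from each other.
We know of no earlier pair of closed hyperbolic manifolds of the same dimension $n\geq4$ whose factors were shown to be non-isomorphic.

Part of our argument parallels the method by which Brannan and Vergnioux \cite{BV18} and Elzinga \cite{E20}, building on \cite{J16,S16}, proved strong $1$-boundedness for free orthogonal quantum groups.
One differentiates the defining relations and recognises the derivative as a geometric operator, in their case one built from the edge-reversing operator.
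Its behaviour at the bottom of the spectrum then shows that the linearised relations have essentially no solutions in the coarse bimodule.
For $\Gamma$, the geometric operator is the exterior derivative on hyperbolic space, and we evaluate it in other bimodules as well.
When $n\geq4$, the linearised relations can only be solved non-trivially in a representation whose coefficients decay no faster than $e^{-|\gamma|}$ on average.
On the other hand, if $\s{L}\Gamma=\s{L}\Lambda$, then the complementary series of $\Lambda$ deforms $\s{L}\Gamma$ and produces a solution.
We show that this solution lies in a bimodule whose coefficients decay like $e^{-|\lambda|}$.
Comparing the two rates ties the length of $\gamma\in\Gamma$ to the lengths of the $\lambda\in\Lambda$ in its Fourier expansion.

Two difficulties arise in carrying this out.
First, an isomorphism has no regularity, so the solution is only obtained in an ultraproduct on which the factor does not act normally.
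The Akemann--Ostrand argument of Skandalis \cite{Sk88} and Ozawa \cite{Oz04} handles the normal part.
We handle the rest by a self-improving Cauchy--Schwarz estimate.

Second, a comparison of lengths up to a bounded error does not in itself determine the volume.
We encode the errors in a measure, constructed in the manner of Patterson \cite{Pa76}, whose Laplace transform sees $\vol(\Gamma)$ at $0$ and $\vol(\Lambda)$ at $n-1$.
Positive definiteness of the spherical functions makes this transform real on the middle line, and hence symmetric.

Several further ingredients are borrowed.
Playing a deformation against rigidity is Popa's method \cite{Po06}, and its infinitesimal form is due to Peterson \cite{Pe09}.
The passage from almost invariant vectors to harmonic forms goes back to Mok \cite{Mo95}, Korevaar and Schoen \cite{KS97}, and Shalom \cite{Sh00}.
Following the complementary series to its endpoint modulo compact operators is an idea of Kasparov \cite{Ka84}.

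Section \ref{sec:prelim} collects the harmonic analysis and operator algebra that we need.
Section \ref{sec:DRG} constructs the deformation, linearises the relations, and compares the two length functions.
The functional equation is the subject of Section \ref{sec:FE}, and Section \ref{sec:MR} contains the main theorem and its consequences.

\section{Preliminaries}\label{sec:prelim}

Fix $n\geq4$ and put $\delta=n-1$.
Let $X$ be hyperbolic $n$-space, with base point $o$, boundary sphere $S$, and isometry group $G$.
For $g\in G$ we set $|g|=\dist(o,go)$.
The letters $\Gamma$ and $\Lambda$ denote torsion-free cocompact lattices in $G$.
Such a group has at most $Ce^{\delta R}$ elements with $|\gamma|\leq R$, and its non-trivial elements have cyclic centralisers.
Inner products are linear in the first variable, and the constants $C,c>0$ may change from line to line.

\subsection{Spherical Functions}\label{ssec:SF}

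We refer to \cite[Chapter IV]{He84} and \cite{GZ95} for the facts in this subsection.
Let $\Delta\geq0$ be the Laplacian and put $\theta_t=t(\delta-t)$.
The \emph{spherical function} $\vph_t(r)$ is the radial solution of $\Delta\vph=\theta_t\vph$ with $\vph_t(0)=1$.
Call $t$ \emph{admissible} if $0\leq t<\delta/2$, or if $t=\delta/2+is$ with $s\in\R\setminus\{0\}$.
In that case $g\mapsto\vph_t(|g|)$ is real and positive definite, and as $r\to\infty$,
\begin{equation}\label{eq:asym}
\vph_t(r)=
\begin{cases}
\mathbf{c}(t)e^{-tr}+o(e^{-tr}) & \text{if } 0\leq t<\delta/2,\\
\mathbf{c}(t)e^{-tr}+\mathbf{c}(\bar t)e^{-\bar tr}+o(e^{-\delta r/2}) & \text{if } \re t=\delta/2 .
\end{cases}
\end{equation}
For $\re a>\delta/2$, the resolvent $(\Delta-\theta_a)^{-1}$ on $X$ has a radial kernel $\s{G}_a$.
It extends holomorphically to $\re a>0$.
Locally uniformly in $a$, it is locally integrable and satisfies
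\begin{equation}\label{eq:green}
\s{G}_a(r)=\mathbf{g}(a)e^{-ar}+O(e^{-(\re a+1)r})\qquad(r\to\infty).
\end{equation}
Evaluating the Wronskian of $\vph_t$ and $\s{G}_{\delta-t}$ at $0$ and at infinity gives, for admissible $t$,
\begin{equation}\label{eq:wronski}
(\delta-2t)\,\mathbf{c}(t)\,\mathbf{g}(\delta-t)=C_n^{-1},\qquad C_n=2^{-\delta}\vol(S^{n-1}).
\end{equation}
In particular $\mathbf{c}(t)\neq0$.

\subsection{The Complementary Series}

Let $H=L^2(S)$ for the round probability measure, let $\Omega\in H$ be the constant function $1$, and let $P_l$ project onto the spherical harmonics of degree $l$.
For $0\leq t\leq\delta/2$, the group $G$ acts on $C^\infty(S)$ by $f\mapsto|(g^{-1})'|^t\,f\circ g^{-1}$.
The hyperbolic one-parameter group attached to a linear function $y$ on $S$ has generator $f\mapsto tyf-\nabla y\cdot\nabla f$.
On a harmonic of degree $l$ this equals
\[
(l+t)P_{l+1}(yf)-(l+\delta-1-t)P_{l-1}(yf).
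\]
Hence the norm $\sum_l a_l\norm{P_lf}^2$ is invariant when $(l+t)a_{l+1}=(l+\delta-t)a_l$.
For $t>0$ take $a_0=1$.
Rescaling degree $l$ by $a_l^{1/2}$ gives a unitary representation $\pi_t$ on $H$ with $\ip{\pi_t(g)\Omega}{\Omega}=\vph_t(|g|)$.
For $t=0$ we work modulo constants and take $a_1=1$.
This gives a representation $\sigma$ on $H_\sigma=H\ominus\C\Omega$, and we put $\pi_0=1\oplus\sigma$.
All $\pi_t$ commute with complex conjugation, and $\pi_{\delta/2}$ is the quasi-regular representation.

\begin{lem}\label{lem:CS}
\begin{enumerate}[(i)]
\item For $g\in G$, the map $t\mapsto\pi_t(g)$ is norm continuous on $[0,\delta/2]$, and $\pi_t(g)-\pi_{\delta/2}(g)$ is compact.
\item If $\eta$ is a spherical harmonic of degree $l\geq1$, then $|\ip{\sigma(g)\eta}{\eta}|\leq Ce^{-|g|}$ for all $g\in G$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The stabiliser of $o$ acts in the same way for all $t$.
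The generators above become
\[
D_t=\sum_{l\geq0}\sqrt{l(l+\delta)+\theta_t}\;(P_{l+1}yP_l-P_lyP_{l+1}).
\]
The coefficients of $D_t-D_{t'}$ tend to $0$ as $l\to\infty$, and they are bounded by $|\theta_t-\theta_{t'}|^{1/2}$.
So $D_t-D_{t'}$ is compact, of norm at most $C|\theta_t-\theta_{t'}|^{1/2}$.
Duhamel's formula and the Cartan decomposition give the claim.

(ii) The coefficient equals $\int_S(\eta\circ g^{-1})\bar\eta$.
There are points $b_\pm\in S$ such that $|g^{-1}b-b_-|\leq Ce^{-|g|}|b-b_+|^{-1}$ for all $b\in S$.
Since $\eta$ has mean zero, we may subtract $\eta(b_-)$ from $\eta\circ g^{-1}$.
As $\eta$ is Lipschitz and $|b-b_+|^{-1}$ is integrable, the estimate follows.
\end{proof}

\subsection{Tempered Representations and Bimodules}\label{ssec:temp}

The \emph{growth rate} of a function $f$ on $\Gamma$ is
\[
\gr(f)=\limsup_{R\to\infty}\frac1R\log\sum_{|\gamma|\leq R}|f(\gamma)| .
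\]
For a vector $\zeta$ in a unitary representation $\kappa$, we write $\gr(\zeta)$ for the growth rate of $\ip{\kappa(\cdot)\zeta}{\zeta}$.
A representation is \emph{tempered} if it is weakly contained in the regular one, a property that passes to ultrapowers.
The rapid decay property \cite{Jo90} gives
\begin{equation}\label{eq:temp}
\gr(\zeta)\leq\delta/2\quad\text{for every vector $\zeta$ in a tempered representation.}
\end{equation}
The conjugation representation on $\ell^2(\Gamma\setminus\{e\})$ is tempered, because its stabilisers are amenable.

The action of $\Lambda$ on $S$ is topologically amenable.
Thus the full and reduced crossed products $C(S)\rtimes\Lambda$ coincide and are nuclear, and $C^*_r\Lambda$ is exact \cite[Chapters 4 and 5]{BO08}.
We will use exactness through the following result.

\begin{thm}[{\cite[Lemma 9.2.9 and Theorem 9.3.1]{BO08}}]\label{thm:exact}
Let $A$ be an exact, weakly dense C$^*$-subalgebra of a von Neumann algebra $\s{N}$.
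Let $\Phi$ be a representation of the algebraic tensor product $\s{N}\odot\s{N}^{\mathrm{op}}$ that is normal on both factors.
If $\Phi$ is continuous for the minimal norm on $A\odot A^{\mathrm{op}}$, then it is so on $\s{N}\odot\s{N}^{\mathrm{op}}$.
\end{thm}

Our bimodules will not always be normal.
Any representation of $\s{N}$ is the direct sum of a normal and a singular one, the projections being central in the von Neumann algebra it generates \cite[Theorem III.2.14]{Ta79}.
If $\psi$ is a singular positive functional, then every non-zero projection dominates a non-zero projection annihilated by $\psi$ \cite[Theorem III.3.8]{Ta79}.
When $\s{N}$ has a faithful finite trace, exhaustion therefore gives projections $q$ of arbitrarily small trace with $\psi(1-q)=0$.

\subsection{Equivariant Forms}

Let $\kappa$ be a unitary representation of $\Gamma$ on a Hilbert space $K$.
A $K$-valued differential form $\beta$ on $X$ is \emph{equivariant} if $\gamma^*\beta=\kappa(\gamma)\beta$ for all $\gamma$.
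Its $L^2$-norm is computed over $\Gamma\backslash X$.
We write $L^2(\kappa)$ for the Hilbert space of equivariant functions, on which $\Delta$ is a positive self-adjoint operator.
An equivariant $1$-form is \emph{harmonic} if $\dd\beta=0$ and $\dd^*\beta=0$.
The local elliptic estimates hold with constants independent of $\kappa$.
Thus bounds on all the norms $\norm{\Delta^i\beta}$ give uniform bounds on $\beta$ and its derivatives.

Suppose that $K$ is an $\s{L}\Gamma$-bimodule and that $\kappa$ is the conjugation action.
Evaluate in $K$ the free derivative of a set of defining relations of $\Gamma$.
Its kernel consists of the derivations $\C\Gamma\to K$, or equivalently of the $1$-cocycles of $\kappa$.
Modulo inner derivations, these are the closed equivariant $1$-forms modulo exact ones.
So $\dd\beta=0$ is the linearisation of the relations, and we will use it only in this form.

\section{Deformations, Relations, and Growth}\label{sec:DRG}

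\subsection{Fourier Coefficients}

From now on assume that $\s{L}\Gamma\cong(\s{L}\Lambda)^\alpha$.
Put $\s{N}=M_N(\C)\ox\s{L}\Lambda$ for some $N\geq\alpha$, and choose a projection $p\in\s{N}$ with $(\Tr\ox\tau_\Lambda)(p)=\alpha$.
We identify $\s{L}\Gamma$ with $\s{M}=p\s{N}p$, and normalise the trace $\tau$ on $\s{N}$ by $\tau(p)=1$.
The canonical unitaries are denoted by $u_\gamma\in\s{M}$ and $v_\lambda\in\s{L}\Lambda$.
Let $Q_\lambda$ be the projection of $L^2\s{N}$ onto $M_N(\C)\ox v_\lambda$, and set
\[
w(\gamma,\lambda)=\norm{Q_\lambda u_\gamma}_2^2,\qquad F_b(\gamma)=\sum_{\lambda\in\Lambda}w(\gamma,\lambda)e^{-b|\lambda|}.
\]

\begin{lem}\label{lem:w}
\begin{enumerate}[(i)]
\item We have $\sum_\lambda w(\gamma,\lambda)=1$ and $\sum_\gamma w(\gamma,\lambda)=\alpha^2+f(\lambda)$, where $f$ is bounded and $\gr(f)\leq\delta/2$.
\item If $0\leq b<\delta$, then $\sum_{|\gamma|\leq R}F_b(\gamma)\leq Ce^{(\delta-b)R}$. If $b>0$, then $F_b$ vanishes at infinity.
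\end{enumerate}
\end{lem}

\begin{proof}
(i) The first identity is Parseval's.
The $u_\gamma$ form an orthonormal basis of $p(L^2\s{N})p$, so the second sum is the trace of $x\mapsto Q_\lambda(pxp)$.
Computing with matrix units, this trace is $\tau_\Lambda(v_\lambda^*zv_\lambda z)$, where $z=(\Tr\ox\mathrm{id})(p)$.
Since $\tau_\Lambda(z)=\alpha$, the function $f$ is the coefficient of $z-\alpha$ in the conjugation representation on $\ell^2(\Lambda\setminus\{e\})$.
Now apply \eqref{eq:temp}.

(ii) Bound the terms with $|\lambda|>R$ using the first sum in (i), and the remaining terms using the second.
The last claim holds because $w(\cdot,\lambda)$ vanishes at infinity for each $\lambda$.
\end{proof}

\subsection{Deformations}

A unitary representation $\pi$ of $\Lambda$ on $H_\pi$ gives, by Fell absorption, a normal homomorphism
\[
\rho_\pi\colon\s{N}\to\s{N}\,\bar\ox\,B(H_\pi),\qquad x\ox v_\lambda\mapsto x\ox v_\lambda\ox\pi(\lambda).
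\]
Letting $\s{N}$ act by $\rho_\pi$ on the left, and on the first leg on the right, makes $L^2\s{N}\ox H_\pi$ an $\s{N}$-bimodule.
For any $\s{N}$-bimodule $K$, the group $\Gamma$ acts on $pKp$ by $\kappa(\gamma)\zeta=u_\gamma\zeta u_\gamma^*$.
For $\zeta\in K$ we put $\gr(\zeta)=\gr(p\zeta p)$.

The coefficient of the vector $p(1\ox\eta)p$ is $\sum_\lambda w(\gamma,\lambda)\ip{\pi(\lambda)\eta}{\eta}$.
In particular, for admissible $t$ the real function
\begin{equation}\label{eq:ft}
f_t(\gamma)=\sum_{\lambda\in\Lambda}w(\gamma,\lambda)\vph_t(|\lambda|)
\end{equation}
is positive definite on $\Gamma$.
By \eqref{eq:asym}, it satisfies $|f_t|\leq CF_{\re t}$.

Fix a sequence $t_k\to0$ in $(0,\delta/2)$ and a free ultrafilter $\omega$ on $\mathbb{N}$.
For $j\geq1$ let $\s{E}_j=L^2\s{N}\ox H^{\ox j}$.
Write $\rho_k$ and $\rho_\infty$ for the left actions on $\s{E}_j$ coming from $\pi_{t_k}^{\ox j}$ and $\pi_0^{\ox j}$.
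Let $\s{K}_j$ be the ultraproduct of the bimodules $(\s{E}_j,\rho_k)$.
If $y\in M_N(\C)\ox v_\mu$, then $\norm{\rho_k(x)(y\ox\eta)}=\norm{xy}_2\norm{\eta}$.
With Lemma \ref{lem:CS}(i), this shows that $\rho_k(x)\to\rho_\infty(x)$ strongly for all $x\in\s{N}$.
So we have a decomposition of bimodules
\[
\s{K}_j=(\s{E}_j,\rho_\infty)\oplus\s{K}_j^\infty ,
\]
into the constant sequences and the sequences that tend weakly to $0$ along $\omega$.
The next lemma is the technical core of the paper.

\begin{lem}\label{lem:infty}
Every $\zeta\in\s{K}_j^\infty$ satisfies $\gr(\zeta)\leq\delta/2$.
\end{lem}

\begin{proof}
Let $a\leq\delta$ be the supremum of $\gr(\zeta)$ over all $j\geq1$ and all $\zeta\in\s{K}_j^\infty$.
The bimodule $\s{K}_j^\infty$ is an orthogonal sum of three sub-bimodules.
On the first both actions are normal, on the second the right action is singular, and on the third the left action is singular.
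Coefficients add over this decomposition, so we may treat the summands separately.

\emph{Both actions normal.}
Put $A=M_N(\C)\ox C^*_r\Lambda$.
By Lemma \ref{lem:CS}(i), both actions of $A$ on $\s{K}_j$ agree with those on the ultrapower of $(\s{E}_j,\rho_\infty)$.
The space $\s{E}_j$ has $j+1$ infinite-dimensional tensor legs, namely $\ell^2\Lambda$ and the copies of $H$.
For each leg, consider the projection of $\s{K}_j$ onto the closed span of the ranges of the compact operators on that leg.
These projections commute with each other and with both actions of $A$, and their product is the projection onto $\s{E}_j$.
Hence $\s{K}_j^\infty$ is an orthogonal sum of $A$-bimodules, on each of which the compact operators of some leg act as zero.

On such a summand we represent $C(S)$ through that leg.
On a leg $H$, a function $\phi$ acts by multiplication.
On the leg $\ell^2\Lambda$, we extend $\phi$ continuously to $X\cup S$ and multiply by $\mu\mapsto\phi(\mu o)$.
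In both cases the representation is covariant for the left action of $\Lambda$ and commutes with the right action, because these relations hold modulo compact operators on the leg.
For $H$ this is Lemma \ref{lem:CS}(i), and for $\ell^2\Lambda$ it holds because $\mu o$ and $\mu\lambda o$ have the same limit points as $\mu\to\infty$.

Since $M_N(\C)\ox(C(S)\rtimes\Lambda)$ is nuclear and contains $A$, the representation of $A\odot A^{\mathrm{op}}$ on $\s{K}_j^\infty$ is continuous for the minimal norm.
By Theorem \ref{thm:exact}, the same is true for $\s{N}\odot\s{N}^{\mathrm{op}}$ on the part where both actions are normal.
By Fell absorption $\kappa$ is tempered on this part, so there $\gr(\zeta)\leq\delta/2$.

\emph{Right action singular.}
We may assume that $\zeta=(\zeta_k)$ with $\zeta_k=p\zeta_kp$.
View $\s{E}_j$ as an off-diagonal corner of the $L^2$-space of $\s{N}\,\bar\ox\,B(H^{\ox j}\oplus\C)$, with trace $\tr=\tau\ox\Tr$.
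The polar decomposition reads $\zeta_k=|\zeta_k^*|^{1/2}V_k|\zeta_k|^{1/2}$, where
\[
|\zeta_k|\in L^2\s{M},\qquad|\zeta_k^*|\in L^2(\s{N}\,\bar\ox\,B(H^{\ox j})).
\]
The Cauchy--Schwarz inequality gives
\begin{align}
|\tr(\zeta_k^*\rho_k(u_\gamma)\zeta_ku_\gamma^*)|^2
&\leq\big\lVert|\zeta_k^*|^{1/2}\rho_k(u_\gamma)|\zeta_k^*|^{1/2}\big\rVert_2^2\;\big\lVert|\zeta_k|^{1/2}u_\gamma^*|\zeta_k|^{1/2}\big\rVert_2^2\nonumber\\
&=\ip{\rho_k(u_\gamma)|\zeta_k^*|\rho_k(u_\gamma)^*}{|\zeta_k^*|}\;\ip{u_\gamma|\zeta_k|u_\gamma^*}{|\zeta_k|}.\label{eq:CS}
\end{align}

We claim that both moduli tend weakly to $0$.
Given $\vep>0$, singularity provides a projection $q\in\s{N}$ with $\norm{q}_2<\vep$ and $\lim_\omega\norm{\zeta_k(1-q)}_2=0$.
We have $|\zeta_k^*|=\zeta_kV_k^*$ and $|\zeta_k|=V_k^*\zeta_k$.
So the pairing of either modulus with a fixed $z\in L^2\cap L^\infty$ is at most
\[
\norm{\zeta_k(1-q)}_2\norm{z}_2+\vep\norm{\zeta_k}_2\norm{z}_\infty ,
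\]
which proves the claim.

Thus $(|\zeta_k|)$ lies in the ultrapower of $L^2\s{M}\ominus\C p$, on which conjugation by $\Gamma$ is tempered.
The limit of the last factor in \eqref{eq:CS} therefore has growth rate at most $\delta/2$.
For the other factor, let $\s{N}$ act on both sides of $L^2(\s{N}\,\bar\ox\,B(H^{\ox j}))$ through $\rho_k$.
Identify the Hilbert--Schmidt operators on $H^{\ox j}$ with $H^{\ox2j}$ by complex conjugation.
The unitary
\[
x\ox v_\mu\ox T\mapsto x\ox v_\mu\ox T\pi_{t_k}^{\ox j}(\mu)^{-1}
\]
is then an isomorphism of this bimodule with $(\s{E}_{2j},\rho_k)$.
These unitaries converge strongly to a unitary, so they preserve weak convergence to $0$.
Hence $(|\zeta_k^*|)$ defines a vector of $\s{K}_{2j}^\infty$, whose growth rate is at most $a$.
Take the limit in \eqref{eq:CS} and sum over $|\gamma|\leq R$ with the Cauchy--Schwarz inequality.
This gives $\gr(\zeta)\leq(a+\delta/2)/2$.

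\emph{Left action singular.}
For $y\in M_N(\C)\ox v_\mu$, put $J_k(y\ox\eta)=y^*\ox\overline{\pi_{t_k}^{\ox j}(\mu)^{-1}\eta}$.
These are antiunitaries with $J_k(x\zeta x')=x'^*(J_k\zeta)x^*$, and they converge strongly to an antiunitary.
They induce an antiunitary of $\s{K}_j^\infty$ that preserves growth rates and exchanges the two actions.
So the bound of the previous case applies.

Altogether $a\leq\max\{\delta/2,(a+\delta/2)/2\}$, and therefore $a\leq\delta/2$.
\end{proof}

We now take $j=1$.
Write $\kappa_k$ for the representation of $\Gamma$ on $p(\s{E}_1,\rho_k)p$.
It contains the vector $\xi_k=p(1\ox\Omega)p$, whose coefficient is $f_{t_k}$, and $\xi_k$ converges to the unit vector $\xi=p\ox\Omega$.
The ultraproduct $\s{K}=p\s{K}_1p$ of the $\kappa_k$ decomposes as
\begin{equation}\label{eq:dec}
\s{K}=\C\xi\oplus(L^2\s{M}\ominus\C p)\oplus\s{H}_\sigma\oplus p\s{K}_1^\infty p,\qquad\s{H}_\sigma=p(L^2\s{N}\ox H_\sigma)p .
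\end{equation}
All vectors in the second and fourth summands have growth rate at most $\delta/2$.

\begin{lem}\label{lem:sigma}
\begin{enumerate}[(i)]
\item There is a total set of vectors $\zeta\in\s{H}_\sigma$ satisfying $|\ip{\kappa(\gamma)\zeta}{\zeta}|\leq C_\zeta F_1(\gamma)$.
\item Let $\zeta_k\in L^2(\kappa_k)$ be unit vectors with $\Delta$-spectrum in $[0,\vep_k]$, where $\vep_k\to0$. Then the pointwise ultralimit of the $\zeta_k$ is a constant function $z\xi$, with $z\in\C$ and $|z|^2=1/\vol(\Gamma)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Take $\zeta=p(y\ox\eta)p$, with $y\in M_N(\C)\ox v_\mu$ and $\eta$ a spherical harmonic of degree at least $1$.
The coefficient is
\[
\sum_\lambda\ip{\sigma(\lambda)\eta}{\eta}\,\ip{(Q_\lambda u_\gamma)y}{y(Q_{\mu^{-1}\lambda\mu}u_\gamma)}.
\]
By Lemma \ref{lem:CS}(ii), it is bounded by $C\sum_\lambda e^{-|\lambda|}\big(w(\gamma,\lambda)+w(\gamma,\mu^{-1}\lambda\mu)\big)\leq C_\zeta F_1(\gamma)$.

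(ii) The $\zeta_k$ and their derivatives are uniformly bounded, and $\norm{\dd\zeta_k}^2\leq\vep_k$.
As $\Gamma\backslash X$ is compact, the ultralimit is a constant equivariant function of norm $1$.
Its value is an invariant vector of $\s{K}$.
A non-zero invariant vector has growth rate $\delta$, so there is none in the second or fourth summand of \eqref{eq:dec}.
There is none in $\s{H}_\sigma$ either, by (i), since $F_1$ vanishes at infinity.
\end{proof}

\subsection{Relations}

We first show that a solution of the linearised relations forces coefficients to decay slowly.
We then produce such a solution in $\s{K}$.

\begin{lem}\label{lem:harm}
Let $\kappa$ be a unitary representation of $\Gamma$, let $\beta$ be an equivariant harmonic $1$-form, and let $\zeta$ be a vector with $\ip{\beta}{\zeta}\not\equiv0$.
Then for all large $R$,
\[
\sum_{|\gamma|\leq R}e^{-\delta|\gamma|/2}|\ip{\kappa(\gamma)\zeta}{\zeta}|\geq c\,e^{(\delta/2-1)R}.
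\]
In particular $\gr(\zeta)>\delta/2$.
\end{lem}

\begin{proof}
Write $\ip{\beta}{\zeta}=\dd\phi$ with $\phi$ a harmonic function on $X$.
Choose $x_0\in X$ and a unit vector $\mathbf{e}$ at $x_0$ with $\dd\phi(\mathbf{e})\neq0$.
Use polar coordinates $(r,b)$ around $x_0$, with the probability measure on the unit sphere, and put $y(b)=b\cdot\mathbf{e}$.
Separation of variables gives
\[
\int\phi(r,b)y(b)\,\dd b=\frac{h(r)}{n}\,\dd\phi(\mathbf{e}),
\]
where $h(0)=0$, $h'(0)=1$, and $(h'\sinh^\delta r)'=\delta h\sinh^{\delta-2}r$.
The function $h$ is positive and increasing for $r>0$.
Since $y$ is an eigenfunction of the sphere with eigenvalue $\delta$, the left-hand side equals $\delta^{-1}\int\nabla_b\phi\cdot\nabla_by\,\dd b$.
Here $\nabla_b\phi$ is $\sinh r$ times the tangential part of $\dd\phi$.
Averaging over $r\in[R,R+1]$, with $R\geq1$, we obtain
\[
\dd\phi(\mathbf{e})=\int_X\dd\phi(Y_R),
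\]
for a vector field $Y_R$ supported in $B(x_0,R+1)$ with $|Y_R|\leq Ce^{-(\delta-1)R}$.

Identify vector fields with $1$-forms.
After unfolding, the last integral is the inner product of $\beta$ with the equivariant form $Z_R=\sum_\gamma(\gamma_*Y_R)\,\kappa(\gamma)\zeta$.
So $\norm{Z_R}\geq c$.
The set $B(x_0,R+1)\cap B(\gamma x_0,R+1)$ is empty unless $|\gamma|\leq2R+C$, and it lies in a ball of radius $R-|\gamma|/2+C$.
Therefore
\[
c\leq\norm{Z_R}^2\leq Ce^{-2(\delta-1)R}\sum_{|\gamma|\leq2R+C}e^{\delta(R-|\gamma|/2)}|\ip{\kappa(\gamma)\zeta}{\zeta}| .
\]
Renaming $2R+C$ as $R$ gives the inequality.
If $\gr(\zeta)\leq\delta/2$, its left-hand side grows subexponentially, which is impossible because $\delta>2$.
\end{proof}

\begin{prop}\label{prop:overlap}
We have $\displaystyle\liminf_{\vep\downarrow0}\,\vep\sum_{\gamma\in\Gamma}F_1(\gamma)e^{-(\delta-1+\vep)|\gamma|}>0$.
\end{prop}

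\begin{proof}
Let $K_k$ be the closed real span of $\kappa_k(\Gamma)\xi_k$.
The inner product is real on $K_k$, because $f_{t_k}$ is real.
There is no non-zero invariant vector in $K_k$, because $f_{t_k}$ vanishes at infinity.
On the other hand $f_{t_k}\to1$ pointwise.
Spreading $\xi_k$ over $X$ with a $\Gamma$-equivariant partition of unity therefore gives $K_k$-valued equivariant functions whose Rayleigh quotients tend to $0$.
So we can choose $K_k$-valued unit vectors $\zeta_k\in L^2(\kappa_k)$ with spectrum in $[0,\vep_k]$, where $\vep_k\to0$, and necessarily $\dd\zeta_k\neq0$.

Put $\beta_k=\dd\zeta_k/\norm{\dd\zeta_k}$.
These closed forms satisfy $\norm{\Delta^i\beta_k}\leq\vep_k^i$ and $\norm{\dd^*\beta_k}^2\leq\vep_k$.
Their derivatives are uniformly bounded, so their pointwise ultralimit is a $\s{K}$-valued harmonic form $\beta$ of norm $1$.

We locate $\beta$ in the decomposition \eqref{eq:dec}.
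Its component in each summand is harmonic.
As the inner product on $K_k$ is real, the form $\ip{\beta_k}{\zeta_k}$ is a multiple of the differential of $x\mapsto\norm{\zeta_k(x)}^2$, and hence is exact on $\Gamma\backslash X$.
By Lemma \ref{lem:sigma}(ii), the harmonic form $\ip{\beta}{\xi}$ on $\Gamma\backslash X$ is then a uniform limit of exact forms.
Its periods vanish, so it is zero.
By Lemma \ref{lem:harm}, the components of $\beta$ in the second and fourth summands also vanish.

Thus $\beta$ takes values in $\s{H}_\sigma$, and it pairs non-trivially with one of the vectors of Lemma \ref{lem:sigma}(i).
Lemma \ref{lem:harm} now gives
\[
\sum_{|\gamma|\leq R}e^{-\delta|\gamma|/2}F_1(\gamma)\geq c\,e^{(\delta/2-1)R}
\]
for all large $R$.
To conclude, multiply by $e^{-(\delta/2-1+\vep)R}$ and integrate over $R$.
\end{proof}

\section{A Functional Equation}\label{sec:FE}

In this section we relate Poincar\'e series to eigenvalues of the Laplacian, and deduce a symmetry of the distribution of $|\lambda|-|\gamma|$.

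Fix a smooth, compactly supported radial function $\chi\geq0$ on $X$ with integral $1$, and put $\hat\chi(t)=\int_X\chi\vph_t$.
This entire function satisfies $\hat\chi(t)=\hat\chi(\delta-t)$ and $\hat\chi(0)=1$, and it is real at admissible $t$.
Given a positive definite function $f=\ip{\kappa(\cdot)\eta}{\eta}$ on $\Gamma$, define $\tilde\eta\in L^2(\kappa)$ by
\[
\tilde\eta(x)=\sum_{\gamma\in\Gamma}\chi(\dist(x,\gamma o))\,\kappa(\gamma)\eta .
\]
Let $\nu_f$ be the spectral measure of $\Delta$ at $\tilde\eta$.

\begin{lem}\label{lem:res}
Let $t$ be admissible, and let $f$ be positive definite with $\sum_{|\gamma|\leq R}|f(\gamma)|\leq Ce^{(\delta-\re t)R}$.
Then
\[
\lim_{\vep\downarrow0}\frac{\vep}{C_n}\,\hat\chi(t)^2\sum_{\gamma\in\Gamma}f(\gamma)e^{-(\delta-t+\vep)|\gamma|}=\mathbf{c}(t)\,\nu_f(\{\theta_t\}).
\]
\end{lem}

\begin{proof}
For $\re a>\delta$ the kernel $\s{G}_a$ is integrable, so it also gives the resolvent on $L^2(\kappa)$.
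Unfolding yields
\begin{equation}\label{eq:res}
\int\frac{\dd\nu_f(\theta)}{\theta-\theta_a}=\sum_{\gamma\in\Gamma}f(\gamma)\,(\chi*\s{G}_a*\chi)(|\gamma|).
\end{equation}
By the mean value property of eigenfunctions, $(\chi*\s{G}_a*\chi)(r)=\hat\chi(a)^2\s{G}_a(r)$ for large $r$.
So the right-hand side is holomorphic on $\re a>\delta-\re t$, and \eqref{eq:res} persists at all non-real $a$ in this half-plane.
When $t$ is real, Stieltjes inversion then shows that $\nu_f([0,\theta_t))=0$, so \eqref{eq:res} holds at the real points too.

Take $a=\delta-t+\vep$, so that
\[
\theta-\theta_a=\theta-\theta_t+\vep(\delta-2t)+\vep^2 .
\]
On the support of $\nu_f$ this has modulus at least $\vep|\delta-2t|$.
By dominated convergence, $\vep$ times the left-hand side of \eqref{eq:res} tends to $\nu_f(\{\theta_t\})/(\delta-2t)$.
On the right-hand side insert \eqref{eq:green}.
The error terms have a bounded sum as $\vep\downarrow0$, and the main sum is $O(1/\vep)$.
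The claim now follows from \eqref{eq:wronski}.
\end{proof}

For $f=1$ and $t=0$ we have $\nu_f(\{0\})=1/\vol(\Gamma)$, and we recover the classical formula
\begin{equation}\label{eq:count}
\lim_{\vep\downarrow0}\frac{\vep}{C_n}\sum_{\gamma\in\Gamma}e^{-(\delta+\vep)|\gamma|}=\frac1{\vol(\Gamma)} .
\end{equation}
It applies to $\Lambda$ as well.

Define positive measures $\mu_\vep$ on $\R$ by
\[
\int\phi\,\dd\mu_\vep=\frac{\vep}{C_n}\sum_{\gamma,\lambda}w(\gamma,\lambda)\,e^{-(\delta+\vep)|\gamma|}\,\phi(|\lambda|-|\gamma|),
\]
and put
\[
m_\vep(t)=\int e^{-ty}\,\dd\mu_\vep(y)=\frac{\vep}{C_n}\sum_{\gamma,\lambda}w(\gamma,\lambda)\,e^{-(\delta-t+\vep)|\gamma|-t|\lambda|}.
\]
By Lemma \ref{lem:w}(ii), $m_\vep(b)$ stays bounded as $\vep\downarrow0$ for each $b\in[0,\delta)$.
Fix a sequence of values $\vep\downarrow0$ along which $\mu_\vep$ converges vaguely to a finite measure $\mu$, and let $m(t)=\int e^{-ty}\,\dd\mu(y)$.
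The bounds on $m_\vep(0)$, and on $m_\vep(b)$ for $b$ close to $\delta$, give uniform integrability.
Hence $m_\vep(t)\to m(t)$ along this sequence whenever $0<\re t<\delta$.

\begin{prop}\label{prop:FE}
\begin{enumerate}[(i)]
\item We have $m(\delta)\leq\alpha^2/\vol(\Lambda)$.
\item If $0<t<\delta/2$, then $\hat\chi(t)^2m(t)=\nu_{f_t}(\{\theta_t\})$.
\item If $0\leq\re t\leq\delta$, then $m(t)=m(\delta-t)$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $0\leq\phi\leq1$ be continuous and supported in $[-L,L]$.
By Lemma \ref{lem:w}(i),
\[
\int\phi(y)e^{-\delta y}\,\dd\mu_\vep(y)\leq e^{\vep L}\,\frac{\vep}{C_n}\sum_{\lambda\in\Lambda}(\alpha^2+f(\lambda))\,e^{-(\delta+\vep)|\lambda|}.
\]
Since $\gr(f)\leq\delta/2$, the right-hand side tends to $\alpha^2/\vol(\Lambda)$ by \eqref{eq:count}.
Now let $\phi$ increase to $1$.
It follows that $m$ is continuous on the closed strip $0\leq\re t\leq\delta$ and holomorphic inside it.

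(ii) Let $t\neq0$ be admissible.
By Lemma \ref{lem:w}(ii), we can apply Lemma \ref{lem:res} to $f_t$.
Insert \eqref{eq:asym} into \eqref{eq:ft}.
The error term does not contribute to the limit.
Indeed, each fixed $\lambda$ contributes $O(\vep)$, and $m_\vep(\re t)$ is bounded.
For real $t$ this gives
\[
\hat\chi(t)^2\mathbf{c}(t)m(t)=\mathbf{c}(t)\nu_{f_t}(\{\theta_t\}),
\]
and we cancel $\mathbf{c}(t)$.

(iii) For $t=\delta/2+is$ with $s\neq0$, the same computation gives
\begin{equation}\label{eq:axis}
\hat\chi(t)^2\big(\mathbf{c}(t)m_\vep(t)+\mathbf{c}(\bar t)I_\vep(s)\big)\longrightarrow\mathbf{c}(t)\,\nu_{f_t}(\{\theta_t\}),
\end{equation}
where
\[
I_\vep(s)=\frac{\vep}{C_n}\sum_{\gamma,\lambda}w(\gamma,\lambda)\,e^{-(\delta/2+\vep)|\gamma|-\delta|\lambda|/2}\,e^{is(|\gamma|+|\lambda|)} .
\]
The function $I_\vep$ is the Fourier transform of a positive measure of total mass $m_\vep(\delta/2)$, which is bounded.
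The mass this measure gives to any compact set tends to $0$.
By the Riemann--Lebesgue lemma, $I_\vep\to0$ weak$^*$ in $L^\infty(\R)$.
By \eqref{eq:axis}, $I_\vep(s)$ also converges along our sequence for all $s$ outside a discrete set.
So its pointwise limit is $0$ almost everywhere.

Consequently $m(t)=\nu_{f_t}(\{\theta_t\})/\hat\chi(t)^2$ for almost every $s$, and this number is real.
By continuity, $m$ is real on the whole line $\re t=\delta/2$.
On that line $m(\delta-t)=m(\bar t)=\overline{m(t)}=m(t)$.
The identity theorem and continuity extend this equality to the closed strip.
\end{proof}

\section{Main Result}\label{sec:MR}

It remains to show that no mass is lost in the passage from $\mu_\vep$ to $\mu$.

\begin{thm}\label{thm:MR}
Let $\Gamma$ and $\Lambda$ be fundamental groups of closed hyperbolic $n$-manifolds, with $n\geq4$.
If $\s{L}\Gamma\cong(\s{L}\Lambda)^\alpha$ for some $\alpha>0$, then $\vol(\Lambda)=\alpha^2\vol(\Gamma)$.
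\end{thm}

\begin{proof}
Proposition \ref{prop:overlap} says that $m(1)>0$.
So $\mu\neq0$, and $m(t)>0$ for every real $t\in[0,\delta]$.
Also $\hat\chi(t_k)>0$, as $\vph_{t_k}$ is positive.
By Proposition \ref{prop:FE}(ii), the function $\tilde\xi_k\in L^2(\kappa_k)$ has a non-zero projection onto the eigenspace of $\Delta$ for the eigenvalue $\theta_{t_k}$.
Normalise this projection to a unit vector $\zeta_k$.
Then
\[
\hat\chi(t_k)^2m(t_k)=|\ip{\tilde\xi_k}{\zeta_k}|^2=\Big|\int_X\chi(\dist(x,o))\,\ip{\xi_k}{\zeta_k(x)}\,\dd x\Big|^2 .
\]
Since $\theta_{t_k}\to0$, Lemma \ref{lem:sigma}(ii) applies to the $\zeta_k$.
Along $\omega$, the right-hand side therefore tends to $1/\vol(\Gamma)$, while the left-hand side tends to $m(0)$.
Using parts (iii) and (i) of Proposition \ref{prop:FE}, we conclude that
\[
\frac{1}{\vol(\Gamma)}=m(0)=m(\delta)\leq\frac{\alpha^2}{\vol(\Lambda)} .
\]
The reverse inequality follows by applying the same argument to $\s{L}\Lambda\cong(\s{L}\Gamma)^{1/\alpha}$.
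\end{proof}

\begin{cor}\label{cor:MR}
Let $\Gamma$ be the fundamental group of a closed hyperbolic $n$-manifold, with $n\geq4$.
\begin{enumerate}[(i)]
\item The II$_1$ factor $\s{L}\Gamma$ has trivial fundamental group.
\item Up to isometry, only finitely many closed hyperbolic $n$-manifolds $Y$ satisfy $\s{L}\pi_1(Y)\cong\s{L}\Gamma$.
\item Finite index subgroups of $\Gamma$ with different indices have non-isomorphic factors. In particular, the subgroups of finite index give infinitely many isomorphism classes.
\end{enumerate}
\end{cor}

\begin{proof}
For (i), take $\Lambda=\Gamma$ in Theorem \ref{thm:MR}.
For (ii), all such $Y$ have the same volume.
By Wang's theorem \cite{Wa72}, for $n\geq4$ there are only finitely many isometry classes of hyperbolic $n$-manifolds whose volume is below a given bound.
For (iii), a subgroup of index $k$ has volume $k\vol(\Gamma)$, and infinitely many indices occur because $\Gamma$ is infinite and residually finite.
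\end{proof}

By proportionality \cite{Lu02}, the factor also determines all $L^2$-Betti numbers of these groups in a fixed dimension $n\geq4$, with the scaling under amplification found in \cite{CS05}.
For even $n$, it determines the Euler characteristic.

\begin{rmk}
The assumption $n\geq4$ is needed in Lemma \ref{lem:harm}, where the growth rate $\delta-1$ of a harmonic form has to exceed the tempered rate $\delta/2$.
For $n=3$ the two rates coincide and our argument gives no conclusion.
For $n=2$ the theorem is false by \cite{S26,OAI26}.
We have not shown that $\s{L}\Gamma\cong\s{L}\Lambda$ implies $\Gamma\cong\Lambda$, which would remove the finite ambiguity in Corollary \ref{cor:MR}(ii).
\end{rmk}

\end{document}
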